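\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bB}{\mathbb B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\jz}{\langle\zeta\rangle}
\newcommand{\te}{\tilde\eta}
\newcommand{\sD}{\sqrt{\cD}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Failure of $\eps$-regularity for the Ericksen--Leslie system]{Failure of $\eps$-regularity at the energy level for the three-dimensional simplified Ericksen--Leslie system}
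\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the simplified Ericksen--Leslie system in three dimensions, which couples the Navier--Stokes equations to the harmonic map heat flow into $\bS^2$. Each of these equations has an $\eps$-regularity estimate in terms of quantities controlled by its energy. We prove that the corresponding estimate for the coupled system is false. There are smooth unforced solutions on the unit cylinder whose velocity, pressure, dissipation and space-time Dirichlet energy are arbitrarily small in the natural norms, while the velocity and the director gradient are arbitrarily large near the vertex. Local-in-space smoothing fails as well. The solutions contain a ring of degree-one bubbles of thickness $\lambda$. We show that the backflow contracts this ring at $\log(1/\lambda)$ times its curvature, and that the ring survives long enough to outrun diffusion.
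\end{abstract}
\maketitle

\section{Introduction}

The Ericksen--Leslie equations describe a nematic liquid crystal by the velocity $u$ of an incompressible fluid and a unit vector field $d$, the director; see \cite{Er,Les} and the survey \cite{LW14}. In the simplified model of Lin \cite{Lin89}, the Navier--Stokes equations are coupled to the harmonic map heat flow into $\bS^2$. Both equations have a partial regularity theory, which in each case rests on an $\eps$-regularity theorem. For a Navier--Stokes flow on the unit parabolic cylinder, smallness of $\int(|u|^3+|P|^{3/2})$ gives an interior bound for $u$ \cite{CKN,Lin98}. For a smooth harmonic map flow, smallness of $\int|\nabla d|^2$ gives an interior bound for $\nabla d$ \cite{St88,CS,Fel,CLL}. These criteria are useful because the energy controls the integrals that appear in them.

For the coupled system in three dimensions, partial regularity is an open problem, see \cite[Question~2.2]{LW14}. The available criterion, due to Hineman and Wang \cite{HW}, asks that $\nabla d$ be small in $L^3$, and the energy does not control this norm. To follow the route of the two classical theories, one needs the criterion with the exponent $2$ in place of $3$.

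In this paper, we show that this estimate is false. Our main result, Theorem~\ref{thm:main}, provides smooth solutions for which the quantities in both classical criteria, and in addition the whole dissipation, are arbitrarily small, and which obey no interior bound. By Corollary~\ref{cor:local}, a ball in which the data are trivial can also lose its regularity bounds in an arbitrarily short time.

The mechanism is hydrodynamic. A thin tube whose cross-sections carry a harmonic sphere is under tension, and it pulls on the fluid with a force proportional to its curvature. The mobility of a filament of thickness $\lambda$ in a viscous fluid is of order $\log(1/\lambda)$. The tube should therefore move much faster than under the harmonic map flow alone, while the flow it generates stays small in the energy norms. Theorem~\ref{thm:ring} proves this for a circular ring. The main difficulty is to keep the ring from pinching off, since its own flow shears it at a rate comparable to the time scale of the motion. We combine an $L^2$-estimate for the director with an identity for the dilation mode in which the cutoff radius depends on time.

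Global weak solutions were constructed in \cite{LLW} in two dimensions, and in \cite{LW16} in three dimensions for directors in a hemisphere. Partial regularity is known for the Ginzburg--Landau relaxation with a fixed parameter \cite{LL96} and for the corotational Beris--Edwards model \cite{DHW}. Finite-time singularities of the constrained system were found in \cite{HLLW,LLWWZ}. The logarithmic mobility is classical slender-body theory \cite{Bat}, and the effect of backflow on defect speeds has been studied numerically, for example in \cite{TDY}.

The closest construction is that of D\'avila, del Pino, Pesce and Wei \cite{DPPW}, who produced bubbling along a circle for the harmonic map flow, without fluid. Our proof uses the rigidity theorem of Bernand-Mantel, Muratov and Simon \cite{BMS}, and a Bochner formula for the antiholomorphic derivative of the kind used in \cite{Top,SW}. Testing against a truncated dilation mode is familiar from \cite{GNT,RS}. We are not aware of an earlier counterexample to the estimate for smooth unforced solutions. Its scope should be stated clearly: our solutions are smooth, and what fails is the a priori estimate. We do not decide whether partially regular weak solutions exist for all data.

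Section~\ref{sec:setting} contains the setting, the main results and the energy estimate. In Section~\ref{sec:apriori}, we decompose the director and derive a priori bounds. Section~\ref{sec:thickness} controls the thickness of the ring. In Section~\ref{sec:motion}, we find the law of motion and complete the proofs. Auxiliary results are proved in Appendix~\ref{app}.

\section{Setting of the problem and main results}\label{sec:setting}

We write $\bB_s$ for balls in $\R^3$ and $B_s$ for discs in $\R^2$. The north pole of $\bS^2$ is $e=(0,0,1)$, and $e_1=(1,0)\in\R^2$.

\subsection{The simplified Ericksen--Leslie system}
With all physical constants equal to one, the system reads
\begin{equation}\label{eq:EL}
\left\{\begin{aligned}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla P&=-(\nabla d)^\top M,&\dv u&=0,\\
\partial_td+u\cdot\nabla d&=M:=\Delta d+|\nabla d|^2d,\qquad&|d|&=1.
\end{aligned}\right.
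\end{equation}
This is the usual system with force $-\dv((\nabla d)^\top\nabla d)$ and pressure $P-\frac12|\nabla d|^2$. It is invariant under $(u,P,d)\mapsto(Ku,K^2P,d)(K^2t,Kx)$.

\subsubsection{Geometric setting}
Fix $T>0$ and $\ell\ge T+10$, and let $B=B_\ell(0)$. For a large parameter $L$, we use cylindrical coordinates $(r,z)$ and set
\[
y=(r-L,z),\qquad \Omega_L=\{x\in\R^3:y\in B\},\qquad \varrho=r/L,\qquad\lambda_0=\exp(-L).
\]
We identify $\R^2$ with $\mathbb C$ and use the coordinate $W=(d_1+id_2)/(1+d_3)$ on $\bS^2$. The bubble of thickness $\lambda$ and center $\xi$ is the harmonic map with $W=\lambda/\zeta$, where $\zeta=y-\xi$, that is,
\[
U_{\lambda,\xi}(y)=\frac{(2\lambda\zeta_1,\,-2\lambda\zeta_2,\,|\zeta|^2-\lambda^2)}{\lambda^2+|\zeta|^2}.
\]

\subsubsection{Initial and boundary conditions}
Let $\chi_0$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. We prescribe
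\begin{equation}\label{eq:data}
u_0=0,\qquad W(d_0)=\lambda_0\chi_0(|y|)/y,\qquad (u,d)=(0,e)\ \text{ on }\partial\Omega_L .
\end{equation}
By the standard local theory, see \cite{LLW,LiW}, there is a unique strong solution. It is smooth for $t>0$ and continues as long as the subcritical norm $\|u\|_{H^1}+\|d\|_{H^2}$ stays bounded. We normalize $P$ to have mean zero on $\Omega_L$.

\subsection{Statements of the main results}

\begin{thm}\label{thm:main}
For every $\eps>0$ there is a solution of \eqref{eq:EL}, smooth on $[-1,0]\times\overline{\bB_1}$, such that
\begin{equation}\label{eq:small}
\sup_{-1\le t\le0}\int_{\bB_1}|u|^2+\int_{-1}^0\!\int_{\bB_1}\bigl(|u|^3+|P|^{3/2}+|\nabla d|^2+|\nabla u|^2+|M|^2\bigr)\le\eps
\end{equation}
and $\sup_t\int_{\bB_1}|\nabla d|^2\le17\pi$, but
\[
|u(0,0)|\ge1/\eps\qquad\text{and}\qquad\osc_{\bB_\eps}d(0,\cdot)\ge1 .
\]
\end{thm}

The next statement contrasts with local-in-space smoothing for the Navier--Stokes equations \cite{JS} and for the harmonic map flow \cite{St88}.

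\begin{cor}\label{cor:local}
For every $\eps>0$ there are a smooth bounded domain $\Omega\supset\bB_1$, a time $0<t_0\le\eps$, and a solution of \eqref{eq:EL}, smooth on $(0,t_0]\times\Omega$ and equal to $(0,e)$ on $\partial\Omega$, whose smooth initial data satisfy
\[
u_0=0\ \text{ in }\Omega,\qquad d_0=e\ \text{ in }\bB_1,\qquad\sup_{x}\int_{\bB_1(x)\cap\Omega}|\nabla d_0|^2\le17\pi,
\]
and for which $|u(t_0,0)|\ge1/\eps$ and $\osc_{\bB_\eps}d(t_0,\cdot)\ge1$.
\end{cor}

Both results follow from a description of the solution with data \eqref{eq:data}. By uniqueness, this solution is axisymmetric without swirl, and $d$ depends only on $(t,y)$. We regard $u=(u_1,u_2)$, the radial and axial velocity, as a field on $B$. From now on, unlabelled integrals are taken over $B$ with respect to $dy$, and $\|\cdot\|$ is the norm of $L^2(B)$.

\begin{thm}\label{thm:ring}
There are $\kappa,C>0$, depending on $T$ and $\ell$, such that for all large $L$ the solution of \eqref{eq:EL}, \eqref{eq:data} exists on $[0,T]$. Moreover, there are continuous functions $\lambda(t)$ and $\xi(t)$ for which the following hold, the limits being uniform in $t\in[0,T]$ as $L\to\infty$.
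\begin{enumerate}[(i)]
\item $\kappa\lambda_0\le\lambda\le2\lambda_0$, $\ \|\nabla(d-U_{\lambda,\xi})\|\to0$, and $\osc_{B_1(\xi)}d\ge1$.
\item $\xi(t)\to-te_1$ and $\int_0^t\bar u\to-te_1$, where $\bar u$ is the mean of $u$ over $B_\lambda(\xi)$.
\item $\|u(t)\|^2+\int_0^T(\|\nabla u\|^2+\|M\|^2)\le C/L$, and $P\to0$ in $L^{3/2}((0,T)\times B)$.
\end{enumerate}
\end{thm}

\begin{rem}
The ring has curvature close to $1/L$ and $\log(1/\lambda)=L+O(1)$. Its speed $1$ is thus the curvature multiplied by $\log(1/\lambda)$. Since $T$ is arbitrary, the distance traveled can be any multiple of the diffusion length $\sqrt T$.
\end{rem}

\subsection{Energy control in the meridian plane}
Derivatives now refer to $y$, and we extend $d$ by $e$ to $\R^2$. With $\tau=\Delta d+|\nabla d|^2d$, we have $M=\tau+\partial_1d/r$ and
\begin{equation}\label{eq:dir}
\partial_td+(u-e_1/r)\cdot\nabla d=\tau,\qquad\dv(\varrho u)=0 .
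\end{equation}
Uniqueness also gives $d(y_1,-y_2)=\sigma d(y)$ with $\sigma=\operatorname{diag}(1,-1,1)$, and $u_2$ is odd in $y_2$. Set
\[
Q=\partial_1d+d\times\partial_2d,\qquad J=d\cdot(\partial_1d\times\partial_2d).
\]
Then $|Q|^2=|\nabla d|^2-2J$. As $d$ has degree one, $\|\nabla d\|^2=8\pi+\|Q\|^2$.

The trace-free part $S$ of $(\partial_id\cdot\partial_jd)$ satisfies $|S|\le C|Q||\nabla d|$, because $2S_{11}=Q\cdot(\partial_1d-d\times\partial_2d)$ and $S_{12}=Q\cdot\partial_2d$. For $X\in H^1_0(B;\R^2)$ with $\dv(\varrho X)=0$, the momentum equation gives
\begin{equation}\label{eq:mom}
\int\varrho\Bigl(\partial_tu\cdot X-u\otimes u:\nabla X+\nabla u:\nabla X+\frac{u_1X_1}{r^2}\Bigr)=\int\varrho\,S:\nabla X-\frac1{2L}\int|\nabla d|^2X_1 .
\end{equation}

Let $D_i$ be the covariant derivative along $d$, and put $\bar DY=D_1Y+d\times D_2Y$. Since $\tau=D_1Q-d\times D_2Q$, every tangent field $Y$ that vanishes on $\partial B$ satisfies
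\begin{equation}\label{eq:parts}
\int\tau\cdot Y=-\int Q\cdot\bar DY .
\end{equation}

Finally, we define
\[
E=\frac12\int\varrho\,(|u|^2+|\nabla d|^2),\qquad\cD=\|\nabla u\|^2+\|M\|^2+\frac1L .
\]
The energy identity gives $-\dot E\ge\frac12(\cD-1/L)$. The density $|\nabla d_0|^2$ is radial and $\|Q(0)\|\le C\lambda_0$, so $E(0)=4\pi+O(\lambda_0^2)$. Since $\varrho\ge1-\ell/L$, it follows that, as long as the solution exists and $t\le T$,
\begin{equation}\label{eq:energy}
\|u(t)\|^2+\|Q(t)\|^2+\int_0^t\cD\le\frac CL,\qquad\|\tau\|\le C\sD .
\end{equation}

\section{Decomposition of the director and a priori estimates}\label{sec:apriori}

\subsection{Modulation}
The rigidity theorem \cite[Theorem~2.4]{BMS} states that every degree-one map $d\in\dot H^1(\R^2;\bS^2)$ satisfies
\begin{equation}\label{eq:rigid}
\inf_{O\in SO(3),\,\lambda>0,\,\xi\in\R^2}\int_{\R^2}|\nabla(d-OU_{\lambda,\xi})|^2\le C\Bigl(\int_{\R^2}|\nabla d|^2-8\pi\Bigr).
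\end{equation}
The next two lemmas are proved in Appendix~\ref{app}.

\begin{lem}\label{lem:mod}
For large $L$, the infimum in \eqref{eq:rigid} for $d(t)$ is attained at a unique triple $(O,\lambda,\xi)$, which is continuous in $t$ and smooth for $t>0$. Here $\xi_2=0$, $O$ is a rotation about the second axis, and $\lambda(0)/\lambda_0\to1$, $\xi(0)\to0$ as $L\to\infty$. Moreover,
\begin{equation}\label{eq:speed}
|\dot\lambda|+|\dot\xi-\bar u|\le C\sD .
\end{equation}
\end{lem}

Let $\kappa\in(0,\frac14)$; it will be fixed in Proposition~\ref{prop:thick}. Until the end of Section~\ref{sec:law}, we work on an interval $[0,t_*]\subset[0,T]$ on which the solution exists and
\begin{equation}\label{eq:boot}
\kappa\lambda_0\le\lambda\le2\lambda_0,\qquad|\xi|\le T+1 .
\end{equation}
Constants $c,C$ depend only on $T$ and $\ell$, and in particular not on $\kappa$, $t_*$ or $L$. The lower bound for $L$ and the terms $o(1)$ may depend on $\kappa$, but they are uniform in $t$ and $t_*$. We assume $\log(1/\lambda)\le2L$.

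We write $U=U_{\lambda,\xi}$ and $\jz=\lambda+|\zeta|$, so that $|U-e|\simeq\lambda/\jz$ and $|\nabla U|\simeq\lambda/\jz^2$. Let $\bar f_s$ be the mean of $f\in H^1(B)$ over $B_s(\xi)$. Poincar\'e's inequality on dyadic annuli gives, for $\lambda\le s\le1$,
\begin{equation}\label{eq:log}
\begin{gathered}
|\bar f_s-\bar f_\lambda|\le C\sqrt{1+\log(s/\lambda)}\,\|\nabla f\|,\qquad
\Bigl\|\frac{\lambda(f-\bar f_\lambda)}{\jz^2}\Bigr\|+\int\frac{\lambda|f-\bar f_\lambda|}{\jz^3}\le C\|\nabla f\|,\\
|\bar f_\lambda|\le C\sqrt L\,\|f\|_{H^1},\qquad\|f/\jz\|\le CL\|f\|_{H^1}.
\end{gathered}
\end{equation}
In particular, $|\dot\xi|\le C\sqrt{L\cD}$. We use two remainders and one error size,
\[
\eta=d-U,\qquad\te=d-e-O(U-e),\qquad N=\|Q\|+\lambda .
\]
Since $|\te|\le C\lambda$ on $\partial B$, estimates \eqref{eq:rigid} and \eqref{eq:energy} yield
\begin{equation}\label{eq:te}
\|\te\|_{H^1}\le CN\le CL^{-1/2}\le C\sD .
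\end{equation}

The rotation is controlled by the constraint. With $k=e-Oe$, we have $d-\te=OU+k$, and hence $\bigl|2OU\cdot k+|k|^2\bigr|\le C|\te|$. The map $OU$ sends $B_\lambda(\xi)$ onto a hemisphere with bounded distortion, so the mean of the left-hand side over this disc is at least $c|k|$. By \eqref{eq:log}, we get $|O-\mathrm{Id}|\le C|k|\le C\sqrt LN$. As $\eta=\te+(O-\mathrm{Id})(U-e)$, it follows that
\begin{equation}\label{eq:eta}
|\eta-\te|\le C\sqrt LN\frac\lambda\jz,\qquad|\nabla\eta-\nabla\te|\le C\sqrt LN|\nabla U|,\qquad\|\eta/\jz\|\le CLN .
\end{equation}

\begin{lem}\label{lem:Q}
Let $\cA=B\setminus B_{\ell-2}(0)$. Under \eqref{eq:boot}, the following hold.
\begin{enumerate}[(i)]
\item $\|\nabla d\|_{L^4}^2\le C(\sD+\lambda^{-1})$ and $\|\nabla d\|_{H^1(\cA)}\le C\sD$.
\item $\bigl\||\nabla d|Q\bigr\|+\bigl\||\nabla U|Q\bigr\|\le C\sD$ and $\|Q\|_{L^4}^2\le C\|Q\|\sD$.
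\item The norm $\|u\|_{H^1}+\|d\|_{H^2}$ has a bound on $[0,t_*]$ that may depend on $L$ and $\kappa$, but not on $t_*$.
\end{enumerate}
\end{lem}

\subsection{The $L^2$-estimate and the dissipation on short intervals}
Set
\[
V=\int\varrho\,(1-d_3)=\frac12\int\varrho\,|d-e|^2,\qquad\mu=\lambda_0\sqrt L .
\]
A direct computation gives $V(0)=4\pi\mu^2(1+o(1))$.

\begin{lem}\label{lem:V}
For $0\le s\le t\le t_*$,
\[
V(t)+c\int_s^tN^2\le V(s)+C\mu^2/L .
\]
In particular, $V\le C\mu^2$ and $\int_0^{t_*}N^2\le C\mu^2$.
\end{lem}

\begin{proof}
The field $e^\top=e-d_3d$ vanishes on $\partial B$ and satisfies $\bar De^\top=-d_3Q$. The transport term does not contribute to $\dot V$, and $\int\partial_1d_3=0$. Hence \eqref{eq:parts} gives
\[
\dot V=-\int\tau\cdot\varrho e^\top=\frac1L\int Q\cdot e^\top-\int\varrho\,d_3|Q|^2 .
\]
We have $\|e^\top\|+\|1-d_3\|\le C\sqrt V$. By Lemma~\ref{lem:Q}(ii),
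\[
\dot V+\int\varrho|Q|^2\le C\sqrt V\bigl(L^{-1}\|Q\|+\|Q\|_{L^4}^2\bigr)\le C\sqrt{V\cD}\,\|Q\| .
\]
Thus $\dot V+\frac14\|Q\|^2\le C\cD V$. We conclude by Gr\"onwall's lemma, \eqref{eq:energy}, and $\lambda^2\le4\mu^2/L$.
\end{proof}

The dissipation cannot concentrate in time. We prove this by hole filling.

\begin{lem}\label{lem:short}
There are $\gamma,\beta\in(0,1)$, depending only on $T$ and $\ell$, such that for $0\le s\le t\le t_*$,
\[
L\int_s^t\cD\le C\bigl(t-s+\sqrt{\lambda_0}\bigr)^\gamma,\qquad N(t)\le\lambda_0^\beta .
\]
\end{lem}

\begin{proof}
Let $X$ be admissible in \eqref{eq:mom} with $\|\nabla X\|\le1$. Then $\|X\|_{L^p}\le C\sqrt p$ for $p\ge2$. Taking $p=L$ and using Lemma~\ref{lem:Q}(i), we obtain
\[
\int|\nabla d|^2|X|\le C\sqrt L\,\bigl(\sD+\lambda^{-1}\bigr)^{2/L}\le C\sqrt L\,(1+\sD)\le CL\sD .
\]
Together with Lemma~\ref{lem:Q}(ii) and $\|u\|_{L^4}^2\le C\|u\|\|\nabla u\|$, this gives $|\int\varrho\,\partial_tu\cdot X|\le C\sD$. Consequently,
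\[
\frac12\int\varrho\,\bigl(|u(s)|^2-|u(t)|^2\bigr)\le\int\varrho\,u(s)\cdot(u(s)-u(t))\le C\|\nabla u(s)\|\int_s^t\sD .
\]
For the elastic energy, we write $\varrho=1+\xi_1/L+\zeta_1/L$. Since $|\nabla U|$ is radial, \eqref{eq:te} yields $|\int\zeta_1|\nabla d|^2|\le C(\lambda+\|Q\|^2)$. Therefore
\[
\frac12\int\varrho|\nabla d|^2=4\pi\Bigl(1+\frac{\xi_1}L\Bigr)+\frac12\bigl(1+O(L^{-1})\bigr)\|Q\|^2+O(\lambda_0).
\]
We insert these two relations and $|\dot\xi|\le C\sqrt{L\cD}$ into the energy inequality on $[s,t]$. Young's inequality gives
\begin{equation}\label{eq:hole}
\|Q(t)\|^2+\int_s^t\cD\le C\Bigl((t-s)\|\nabla u(s)\|^2+\|Q(s)\|^2+\frac{t-s}L+\lambda_0\Bigr).
\end{equation}

Fix $t$, let $H(h)=\int_{\max(0,t-h)}^t\cD$, and let $\sqrt{\lambda_0}\le h\le1$. If $t\le2h$, we take $s=0$ in \eqref{eq:hole}. Otherwise we average over $s\in[t-2h,t-h]$ and use Lemma~\ref{lem:V}, noting that $\mu^2/h+\lambda_0\le Ch/L$. In both cases,
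\[
\|Q(t)\|^2+H(h)\le C_1\bigl(H(2h)-H(h)\bigr)+Ch/L .
\]
Hence $H(h)\le\frac{C_1}{1+C_1}H(2h)+Ch/L$. Iterating from $H(2)\le C/L$, we find $H(h)\le Ch^\gamma/L$ for some $\gamma\in(0,1)$. The choice $h=\sqrt{\lambda_0}$ then gives $\|Q(t)\|^2\le C\lambda_0^{\gamma/2}$, and we take $\beta=\gamma/5$.
\end{proof}

The next lemma shows that the part of $d-e$ that leaves the bubble is small in $L^2$.

\begin{lem}\label{lem:low}
For every $\theta>0$ there is $C_\theta$, independent of $L$, such that $\|\te\|\le\theta N+C_\theta\lambda_0$ on $[0,t_*]$.
\end{lem}

\begin{proof}
Let $\varphi$ be a Dirichlet eigenfunction of $B$ with eigenvalue $\nu$, and set $b=\int\varphi\,(d-e)$. By \eqref{eq:dir},
\[
\dot b+\nu b=\int\varphi|\nabla d|^2d+\int(d-e)\dv\bigl(\varphi\,(u-e_1/r)\bigr).
\]
As $\dv u=-u_1/r$, the last term is at most $C_\varphi\mu(\|u\|+1/L)\le C_\varphi\lambda_0$. Next,
\[
|\nabla d|^2d=|Q|^2d+\partial_1\bigl((d-e)\times\partial_2d\bigr)-\partial_2\bigl((d-e)\times\partial_1d\bigr),
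\]
and Lemmas~\ref{lem:V} and \ref{lem:short} give
\[
\int|d-e||\nabla d|\le\int\bigl(|U-e|+|\te|\bigr)|\nabla U|+\|d-e\|\|\nabla\te\|\le C\lambda+C\lambda L^{3/2}N+C\mu N\le C\lambda_0 .
\]
Thus $|\dot b+\nu b|\le C_\varphi(\lambda_0+N^2)$, and so $|b|\le C_\varphi\lambda_0$. Since $\int|U-e|\le C\lambda$, we get $|\int\varphi\te|\le C_\varphi\lambda_0$. By Rellich's theorem, the projection onto the eigenfunctions of sufficiently high index has arbitrarily small norm as a map from $H^1(B)$ to $L^2(B)$. The claim now follows from \eqref{eq:te}.
\end{proof}

\section{Persistence of the thickness}\label{sec:thickness}

\subsection{The dilation mode}
Let $Z=\partial_\lambda U$. Then
\[
|Z|^2=\frac{4|\zeta|^2}{(\lambda^2+|\zeta|^2)^2},\qquad Z_3=-\lambda|Z|^2,\qquad Z\cdot\partial_iU=-\frac{\zeta_i}{2\lambda}|\nabla U|^2 .
\]
For a $C^1$ function $R(t)$ with $\lambda_0^{1-\beta}\le R\le1$, we set
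\[
\chi=\chi_0(|\zeta|/R),\qquad\Lambda(\lambda,R)=\int\chi|Z|^2,\qquad I=\int\chi Z\cdot\eta .
\]
Here $\Lambda=8\pi\log(R/\lambda)+O(1)$ and $R\,\partial_R\Lambda=8\pi+O(\lambda^2/R^2)$.

\begin{lem}\label{lem:dil}
We have $|I|\le CRN$ and
\[
|\Lambda\dot\lambda+\dot I|\le CN\bigl(L\sD+R^{-1}+|\dot R|\bigr).
\]
\end{lem}

\begin{proof}
We first show that every radial function $g$ with $|g|\le1$ and support in $\overline{B_R(\xi)}$ satisfies
\begin{equation}\label{eq:radial}
\Bigl|\int gZ\cdot\eta\Bigr|\le CRN .
\end{equation}
Let $\te_0$ be the mean of $\te$ on circles centered at $\xi$. Poincar\'e's inequality on circles and $|Z|\le2/|\zeta|$ give $\int|gZ||\te-\te_0|\le CR\|\nabla\te\|$. The circular mean of $Z$ is $O(\lambda/\jz^2)$, so $\te_0$ contributes at most $C\lambda L^{3/2}N$ by \eqref{eq:log}. The same bound holds for $\eta-\te$ by \eqref{eq:eta}. Since $\lambda L^{3/2}\le R$, this proves \eqref{eq:radial} and the bound for $I$.

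Put $v=u-\dot\xi-e_1/r$. By \eqref{eq:dir}, $(\partial_t+\dot\xi\cdot\nabla)\eta=\tau-v\cdot\nabla d-\dot\lambda Z$. Hence
\[
\Lambda\dot\lambda+\dot I=\dot R\int\partial_R\chi\,Z\cdot\eta+\dot\lambda\int\chi\,\partial_\lambda Z\cdot\eta-\int\chi Z\cdot(v\cdot\nabla d)+\int\chi Z\cdot\tau .
\]
The first term is at most $C|\dot R|N$ by \eqref{eq:radial}.

For the second term, the normal part of $\partial_\lambda Z$ is $-|Z|^2U$, and its tangential part is $O(\lambda/\jz^3)$. Since $U\cdot\eta=-|\eta|^2/2$, the integral is bounded by $C(\|\eta/\jz\|^2+\|\eta/\jz\|)\le CLN$. Here we used \eqref{eq:eta} and $LN\le1$. By \eqref{eq:speed}, the term is at most $CLN\sD$.

For the transport term, \eqref{eq:speed} and \eqref{eq:log} give
\[
\|v/\jz\|\le CL\sD,\qquad\int|v||\nabla U|/\jz\le C\sD .
\]
With \eqref{eq:te} and \eqref{eq:eta}, these imply $|\int\chi Z\cdot(v\cdot\nabla\eta)|\le CLN\sD$. The remaining part is small because the fluid is incompressible. Indeed, $\chi Z\cdot\partial_iU=\partial_iG$ for a radial function $G$ supported in $\overline{B_R(\xi)}$ with $|G|\le C\lambda/\jz^2$. As $\dv v=-u_1/r+r^{-2}$,
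\[
\Bigl|\int\chi Z\cdot(v\cdot\nabla U)\Bigr|=\Bigl|\int G\dv v\Bigr|\le\frac{C\lambda}L\int\frac{|u|+L^{-1}}{\jz^2}\le C\lambda\sqrt{L\cD}\le CLN\sD .
\]

It remains to treat the tension. Let $\cX_0=\partial_W$ and $\cX_1=W\partial_W$, regarded as real vector fields, with multiplication by $i$ acting as $d\times{}$. Both fields are smooth and holomorphic on $\bS^2$, so $\bar D(\cX_j(d))=\nabla_Q\cX_j$. Moreover, $\nabla\cX_0$ vanishes at $e$, and $Z=\zeta^{-1}\cX_0(U)=\lambda^{-1}\cX_1(U)$. With $\psi=\chi_0(|\zeta|/\lambda)$, we define
\[
Y=\frac{1-\psi}\zeta\,\cX_0(d)+\frac\psi\lambda\,\cX_1(d).
\]
Then $|Y-Z|\le C|\eta|/\jz$. The coefficient $1/\zeta$ is holomorphic, and $\lambda^{-1}\cX_1(d)-\zeta^{-1}\cX_0(d)=O(|\eta|/\lambda)$ on the support of $\nabla\psi$. Since $|\nabla\cX_0(d)|\le C(\lambda/\jz+|\eta|)$, we obtain
\[
|\bar D(\chi Y)|\le CR^{-2}\mathbf 1_{B_R(\xi)}+C|\nabla U|\frac{|\eta|}\jz+C|Q|\Bigl(|\nabla U|+\frac{|\eta|}\jz\Bigr).
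\]
By \eqref{eq:parts}, Lemma~\ref{lem:Q}(ii) and \eqref{eq:eta},
\begin{align*}
\Bigl|\int\chi Z\cdot\tau\Bigr|&\le\frac{CN}R+C\Bigl(\|\tau\|+\bigl\||\nabla U|Q\bigr\|+\|Q\|_{L^4}^2\Bigr)\bigl(\|\eta/\jz\|+\|Q\|\bigr)\\
&\le\frac{CN}R+CLN\sD .\qedhere
\end{align*}
\end{proof}

We rewrite Lemma~\ref{lem:dil} in terms of an averaged thickness. Let
\[
F=\int_0^\lambda\Lambda(\lambda',R)\,d\lambda',\qquad\Gamma=8\pi\log(R/\lambda_0)\ge8\pi\beta L,\qquad A_R=\frac{F+I}\Gamma .
\]
Then $F=\lambda\Gamma+O(\lambda_0)$ and $R\,\partial_RF=8\pi\lambda+O(\lambda_0/L)$. Moreover,
\[
\dot A_R=\frac{\Lambda\dot\lambda+\dot I}\Gamma+\frac{\dot R}{R\Gamma}\bigl(R\,\partial_RF-8\pi A_R\bigr).
\]
Therefore
\begin{equation}\label{eq:A}
|A_R-\lambda|\le C\frac{RN+\lambda_0}L,\qquad
|\dot A_R|\le CN\sD+\frac{CN}L\Bigl(\frac1R+|\dot R|\Bigr)+\frac{C\lambda_0|\dot R|}{L^2R}.
\end{equation}

\subsection{Upper and lower bounds}

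\begin{prop}\label{prop:thick}
There is $\kappa>0$, depending only on $T$ and $\ell$, such that for large $L$ the bounds \eqref{eq:boot} imply $3\kappa\lambda_0\le\lambda\le\frac32\lambda_0$ on $[0,t_*]$.
\end{prop}

\begin{proof}
We first take $R\equiv1$ and normalize
\[
a=A_1/\lambda_0,\qquad m=V/(4\pi\mu^2),\qquad n=N/\mu .
\]
For $s\le t$, put $\alpha^2=\int_s^tn^2$ and $\omega^2=L\int_s^t\cD$. Then \eqref{eq:A}, in which $1/L\le\sD$, and Lemma~\ref{lem:V} give
\begin{equation}\label{eq:am}
|a(t)-a(s)|\le C\alpha\omega,\qquad c\alpha^2\le m(s)-m(t)+o(1).
\end{equation}

We compare $a$ with $m$. Since $\int\chi Z\cdot(U-e)=\lambda\Lambda=F+O(\lambda_0)$, we have
\[
8\pi L\,A_1=\int\chi Z\cdot(d-e)+O(\lambda_0).
\]
As $\Lambda=8\pi L(1+o(1))$, the Cauchy--Schwarz inequality yields, at every time,
\begin{equation}\label{eq:cs}
a^2\le m+o(1)\le1+o(1).
\end{equation}
By Lemma~\ref{lem:low}, we can choose $n_L\to\infty$ with $n_L\le L^{1/4}$, so slowly that $\|\te\|=o(\mu)$ whenever $n\le n_L$. We call such times \emph{good}. Since $\|U-e\|^2=8\pi\lambda^2L(1+o(1))$, we deduce from \eqref{eq:A} that
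\begin{equation}\label{eq:good}
a=\lambda/\lambda_0+o(1)\quad\text{and}\quad m=a^2+o(1)\qquad\text{at good times.}
\end{equation}
The time $0$ is good. Moreover, $\int n^2\le C$, so every $t\in[0,t_*]$ has a good time $s\le t$ with $t-s=o(1)$.

Let $s$ be good and $t\ge s$. Combining \eqref{eq:am}--\eqref{eq:good}, we find
\[
c\alpha^2\le a(s)^2-a(t)^2+o(1)\le2a(s)\bigl(a(s)-a(t)\bigr)+o(1)\le Ca(s)\alpha\omega+o(1).
\]
Consequently,
\begin{equation}\label{eq:step}
\alpha\le Ca(s)\omega+o(1),\qquad|a(t)-a(s)|\le Ca(s)\omega^2+o(1).
\end{equation}
By Lemma~\ref{lem:short}, there is $h_0>0$, depending only on $T$ and $\ell$, such that $a(t)\ge\frac12a(s)-o(1)$ whenever $t-s\le2h_0$. We apply this along a chain of good times that starts at $0$ and has gaps between $h_0$ and $2h_0$. Since $a(0)=1+o(1)$, we obtain
\begin{equation}\label{eq:alow}
a\ge4\kappa-o(1)\quad\text{on }[0,t_*],\qquad\text{where }4\kappa:=2^{-1-T/h_0}.
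\end{equation}
This fixes $\kappa$.

It remains to pass from $a$ to $\lambda$ at an arbitrary time $t\in[0,t_*]$. Choose a good $s\le t$ with $t-s=o(1)$. Then $\omega=o(1)$ by Lemma~\ref{lem:short}, and $\alpha=o(1)$ by \eqref{eq:step}. On $[s,t]$, we now use the cutoff radius
\[
R(t')=\bigl(t-t'+\lambda_0^{2-2\beta}\bigr)^{1/2}.
\]
It satisfies $|\dot R|\le1/R$ and $\int_s^tR^{-2}\le2L$. By \eqref{eq:A} and \eqref{eq:energy},
\[
|A_R(t)-A_R(s)|\le C\mu\alpha L^{-1/2}+C\lambda_0/L=o(\lambda_0).
\]
At time $t$, Lemma~\ref{lem:short} gives $RN\le\lambda_0$. At time $s$, we have $RN\le n_L\mu=o(L\lambda_0)$. Hence $A_R=\lambda+o(\lambda_0)$ at both endpoints, and
\[
\lambda(t)/\lambda_0=\lambda(s)/\lambda_0+o(1)=a(s)+o(1).
\]
The claim follows from \eqref{eq:cs} and \eqref{eq:alow}.
\end{proof}

\section{Motion of the ring and proofs of the main results}\label{sec:motion}

\subsection{The law of motion}\label{sec:law}

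\begin{prop}\label{prop:motion}
Uniformly on $[0,t_*]$, we have $\int_0^t\bar u=-te_1+o(1)$ and $\xi(t)=-te_1+o(1)$.
\end{prop}

\begin{proof}
We test the momentum equation with a truncated Stokeslet. Fix $\theta\in(0,\frac12)$ and let $\delta=\lambda_0^{1-\theta}$. Choose a smooth function $g$ with $|g^{(j)}(s)|\le C_js^{-j}$ for $j\ge1$ and
\[
g=\log(1/\delta)\ \text{ on }[0,\delta/2],\qquad g(s)=\log(1/s)\ \text{ on }[\delta,\tfrac12],\qquad g=0\ \text{ on }[1,\infty).
\]
Let $X^0=(\partial_2,-\partial_1)\bigl(\zeta_2\,g(|\zeta|)\bigr)$ and $X=X^0/\varrho$. Then $X$ is admissible in \eqref{eq:mom}, and
\[
X^0=(1-\theta)Le_1\ \text{ on }B_{\delta/2}(\xi),\qquad|X^0|\le CL,\qquad\|X^0\|\le C,\qquad\|\nabla X^0\|\le C\sqrt L .
\]
We integrate \eqref{eq:mom} over $(0,t)$.

The inertial terms are negligible. Indeed, $|\int u\cdot X^0|\le C\|u\|$, and
\[
\Bigl|\int u\cdot\partial_tX^0\Bigr|=\Bigl|\int(\dot\xi\cdot\nabla u)\cdot X^0\Bigr|\le C\sqrt L\,\cD,\qquad\int|u|^2|\nabla X|\le C\sqrt L\,\|u\|\|\nabla u\|\le C\sD .
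\]
By \eqref{eq:energy}, their total contribution is $O(L^{-1/2})$.

The viscous terms equal $-\int u\cdot\Delta X^0+O(\sD)$. Let $k(s)=-\frac12(s^2g''+3sg')$, which is $1$ on $[\delta,\frac12]$ and $0$ outside $[\delta/2,1]$. Since $\Delta(\zeta_2g)=-2k\zeta_2/|\zeta|^2$, a direct computation gives
\[
\Delta X^0=2\nabla\Bigl(\frac{k\zeta_1}{|\zeta|^2}\Bigr)-\frac{2k'}{|\zeta|}\,e_1 .
\]
The gradient contributes $O(\sD)$, because $\dv u=-u_1/r$. So does the part of the last term in $|\zeta|\ge\frac12$. On $B_\delta(\xi)$, the weight $2k'/|\zeta|$ has integral $4\pi$ and size $O(\delta^{-2})$. By Poincar\'e's inequality and \eqref{eq:log}, the viscous terms therefore equal $4\pi\bar u_1+O(\sqrt{\theta L\cD})$ for large $L$.

We turn to the right-hand side of \eqref{eq:mom}. Outside $B_{\delta/2}(\xi)$, the $L^2$-norm of $\nabla d$ is at most $C(\lambda/\delta+N)$. Hence
\[
\int|S||\nabla X|\le C\delta^{-1}N(\lambda/\delta+N)+CN,
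\]
and the time integral of this expression is $o(1)$ by Lemma~\ref{lem:V}. For the same reason,
\[
\frac1{2L}\int|\nabla d|^2X_1=4\pi(1-\theta)+o(1).
\]

Altogether, $\int_0^t\bar u_1=-(1-\theta)t+O(\sqrt\theta)+o(1)$, and $\theta$ is arbitrary. Since $\bar u_2=0$ by symmetry, the first claim follows. The second follows from \eqref{eq:speed} and \eqref{eq:energy}.
\end{proof}

The estimate for the pressure is proved in Appendix~\ref{app}.

\begin{lem}\label{lem:pressure}
We have $\|P\|_{L^{3/2}((0,t_*)\times B)}=o(1)$.
\end{lem}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:ring}]
The bounds \eqref{eq:boot} hold strictly at $t=0$. Propositions~\ref{prop:thick} and \ref{prop:motion} improve them, and by Lemma~\ref{lem:Q}(iii) the solution cannot break down while they hold. By continuity, we may take $t_*=T$.

Assertion (ii) is Proposition~\ref{prop:motion}, and (iii) follows from \eqref{eq:energy} and Lemma~\ref{lem:pressure}. By \eqref{eq:te}, \eqref{eq:eta} and Lemma~\ref{lem:short}, $\|\eta\|_{H^1}\le C\sqrt L\lambda_0^\beta$. By \eqref{eq:log}, the means of $\eta$ over $B_\lambda(\xi)$ and $B_1(\xi)$ therefore tend to zero. The corresponding means of $U_3$ are $1-2\log2<0$ and $1-o(1)$. This proves (i).
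\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a large $K$, and apply Theorem~\ref{thm:ring} with $T=K^2+2$ and $\ell=T+K+10$. By (ii), for large $L$ there are $t_0\in[T-1,T]$ and $y_0\in B_\lambda(\xi(t_0))$ with $|u(t_0,y_0)|\ge\frac12$. Let $x_0\in\Omega_L$ have meridian coordinates $y_0$. Then $\bB_K(x_0)\subset\Omega_L$, and every axisymmetric $f\ge0$ satisfies
\begin{equation}\label{eq:slice}
\int_{\bB_K(x_0)}f\,dx\le(2K+o(1))\int_{B_K(y_0)}f\,dy .
\end{equation}
We rescale the cylinder $(t_0-K^2,t_0)\times\bB_K(x_0)$ to unit size.

By (iii) and $\int|u|^3\le C\|u\|^2\|\nabla u\|$, all terms in \eqref{eq:small} except the one with $|\nabla d|^2$ tend to zero as $L\to\infty$. By (i) and \eqref{eq:slice},
\[
K^{-1}\int_{\bB_K(x_0)}|\nabla d|^2\,dx\le16\pi+o(1)
\]
at all times. This quantity is $o(1)$ for $t\le t_0-K-1$, because then $|\xi(t)-y_0|\ge K+\frac12$ by (ii). Hence
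\[
K^{-3}\int_{t_0-K^2}^{t_0}\int_{\bB_K(x_0)}|\nabla d|^2\,dx\,dt\le\frac{17\pi(K+1)}{K^2}+o(1).
\]
The rescaled velocity at the vertex has length at least $K/2$. By (i), the rescaled director has oscillation at least $1$ on $\bB_{2/K}$ at the final time. It remains to choose first $K$ and then $L$ large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
We repeat the argument with $t_0\in[K+2,K+3]$. Then $|y_0|>K+1$, so $d_0=e$ on $\bB_K(x_0)$. As in \eqref{eq:slice}, every ball of radius $K$ carries initial energy $\int|\nabla d_0|^2\,dx\le(16\pi+o(1))K$. After rescaling by $K$, the time $t_0$ becomes at most $(K+3)/K^2$.
\end{proof}

\section*{}
\vspace{-2\baselineskip}
\appendix
\section{Proofs of auxiliary results}\label{app}

\subsection{Modulation and elliptic estimates}

\begin{proof}[Proof of Lemma~\ref{lem:mod}]
The maps $OU_{\lambda,\xi}$ form a smooth six-dimensional submanifold of $\dot H^1(\R^2;\R^3)$ modulo constants. It is embedded, since $\nabla(OU_{\lambda,\xi})\rightharpoonup0$ when $(\lambda,\xi)$ leaves all compact sets. Target rotations, translations and dilations act on it transitively by isometries of the ambient space. Hence the nearest-point projection is unique and smooth in a neighborhood of fixed width. By \eqref{eq:rigid} and \eqref{eq:energy}, $d(t)$ lies in this neighborhood.

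The initial values of the parameters follow from $\|\nabla(d_0-U_{\lambda_0,0})\|_{L^2(\R^2)}\le C\lambda_0$. Uniqueness and the reflection symmetry give $\xi_2=0$ and $\sigma O\sigma=O$. Since $O(0)$ is close to the identity, $O(t)$ fixes the second axis by continuity.

Let $\phi=OU_{\lambda,\xi}$, and let $Z_1,\dots,Z_6$ be the tangent fields given by $\lambda\partial_\lambda\phi$, $\lambda\partial_{\xi_i}\phi$ and the infinitesimal rotations. They satisfy $|\Delta Z_j|\le C|\nabla\phi|^2$. We differentiate the relations $\int_{\R^2}\nabla(d-\phi)\cdot\nabla Z_j=0$ in a frame moving with velocity $\bar u$. This gives a linear system for $\dot\lambda/\lambda$, $(\dot\xi-\bar u)/\lambda$ and the angular velocity. Its matrix differs by $O(\|Q\|)$ from a uniformly invertible Gram matrix, and its right-hand sides are $-\int(\partial_td+\bar u\cdot\nabla d)\cdot\Delta Z_j$. Therefore
\[
|\dot\lambda|+|\dot\xi-\bar u|\le C\lambda\int\bigl(|M|+|u-\bar u||\nabla d|\bigr)|\nabla\phi|^2\le C\sD .
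\]
The last step uses the scale-invariant weighted Poincar\'e inequality in \eqref{eq:log}, for $u$ extended by zero.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:Q}]
(i) By \eqref{eq:te}, the energy of $d$ on any disc of radius $s$ is at most $C(N^2+s^2/\lambda^2)$. We use the localized Ladyzhenskaya inequality \cite{St85},
\[
\|\nabla d\|_{L^4}^4\le C\sup_y\int_{B_s(y)}|\nabla d|^2\,\bigl(\|\nabla^2d\|^2+s^{-2}\|\nabla d\|^2\bigr),
\]
with $s$ a small multiple of $\lambda$. Since $\|\nabla^2d\|\le C(\|\tau\|+\|\nabla d\|_{L^4}^2)$, the first bound follows.

Let $\varphi$ be a cutoff equal to $1$ on $\cA$ and to $0$ on $B_{\ell-3}(0)$. On its support, the $H^1$-norm of $d-e$ is at most $CN$. The $H^2$-estimate for $\varphi(d-e)$ and the embedding $W^{1,1}\subset L^2$ give
\[
\|\varphi\nabla^2d\|\le C\bigl(\|\tau\|+N+\|\varphi|\nabla d|^2\|\bigr),\qquad\|\varphi|\nabla d|^2\|\le CN\bigl(\|\varphi\nabla^2d\|+N\bigr).
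\]
As $N$ is small and $N\le C\sD$, both left-hand sides are at most $C\sD$.

(ii) From $\tau=D_1Q-d\times D_2Q$ and $[D_1,D_2]Q=-J\,d\times Q$, we obtain
\[
|\tau|^2=|DQ|^2+J|Q|^2-\partial_1\bigl(Q\cdot(d\times D_2Q)\bigr)+\partial_2\bigl(Q\cdot(d\times D_1Q)\bigr).
\]
Recall that $2J=|\nabla d|^2-|Q|^2$. Now let $\varphi\in C_c^\infty(B)$ equal $1$ on $B_{\ell-2}(0)$. Then
\[
\int\varphi^2\bigl(|DQ|^2+|\nabla d|^2|Q|^2\bigr)\le C\bigl(\|\tau\|^2+\|Q\|^2+\|\varphi|Q|^2\|^2\bigr).
\]
The last term is absorbed, since $\|\varphi|Q|^2\|\le C\|Q\|(\|\varphi DQ\|+\|Q\|)$. Using the proof of (i) on $\cA$, we get
\[
\bigl\|\nabla|Q|\bigr\|+\bigl\||\nabla d|Q\bigr\|\le C\sD .
\]
The $L^4$-bound follows from Ladyzhenskaya's inequality.

Let $q$ be the mean of $|Q|$ over $B_\lambda(\xi)$. By \eqref{eq:te}, $\int_{B_\lambda(\xi)}|\nabla d|\ge c\lambda$. Thus
\[
c\lambda q\le\int_{B_\lambda(\xi)}|\nabla d|\bigl(|Q|+\bigl||Q|-q\bigr|\bigr)\le C\lambda\sD .
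\]
Now \eqref{eq:log}, applied to $|Q|$, gives $\||\nabla U|Q\|\le C\sD$.

(iii) In this part, constants may depend on $L$ and $\kappa$, and $L^2$-norms carry the weight $\varrho$. Let $G=\|\nabla d\|_{L^4}^4$ and $\mathcal Y=\|\nabla u\|^2+\|u_1/r\|^2+\|\partial_td\|^2$. By (i), $G\le C(1+\cD)$. The proof of (i) also gives $G\le C(1+\|M\|^2)$, and $\|M\|\le\|\partial_td\|+\|u\|_{L^4}G^{1/4}$. Hence $G\le C(1+\mathcal Y)$.

We test the momentum equation with $\partial_tu$ and use the $H^2$-estimate for the Stokes operator. We also test the time derivative of the director equation with $\partial_td$. Adding the results gives
\[
\dot{\mathcal Y}+c\bigl(\|u\|_{H^2}^2+\|\nabla\partial_td\|^2\bigr)\le C\bigl(\|u\|_{L^4}^2\|\nabla u\|_{L^4}^2+G^{1/2}\|\partial_td\|_{L^4}^2+G\|u\|_{L^\infty}^2\bigr).
\]
The planar inequalities $\|f\|_{L^4}^2\le C\|f\|\|f\|_{H^1}$ and $\|u\|_{L^\infty}^2\le C\|u\|\|u\|_{H^2}$ yield $\dot{\mathcal Y}\le C(1+\cD)(1+\mathcal Y)$. Thus $\mathcal Y$ is bounded by \eqref{eq:energy}, and so are $G$, $\|M\|$ and $\|d\|_{H^2}$.
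\end{proof}

\subsection{The pressure}

\begin{proof}[Proof of Lemma~\ref{lem:pressure}]
The field $\tilde u=\varrho u$ is divergence free in the plane, and $\Pi=\varrho P$ has mean zero on $B$. They solve
\[
\partial_t\tilde u-\Delta\tilde u+\nabla\Pi=f+\Pi e_1/r,\qquad|f|\le C\Bigl(|u||\nabla u|+|\nabla d||M|+\frac{|u|+|\nabla u|}L\Bigr).
\]
Split $f=f'+f''$, where $f''=f\mathbf 1_\cA$. We have $\|f'\|_{L^1}\le C\sD$. By Lemma~\ref{lem:Q}(i) and interpolation, $\|u\|_{L^3}+\|\nabla d\|_{L^3(\cA)}\le C\cD^{1/6}$, so $\|f''\|_{L^{6/5}}\le C\cD^{2/3}$. Hence $f'\to0$ in $L^2_tL^1_y$ and $f''\to0$ in $L^{3/2}_tL^{6/5}_y$.

Let $(\nabla^\perp\Psi,p)$ solve the Stokes system in $\R^2$ with force $f'$ and zero data. Thus
\[
p=\Delta^{-1}\dv f',\qquad\partial_t\Psi-\Delta\Psi=\Delta^{-1}\operatorname{curl}f'.
\]
The kernel of $p$ is $O(|y|^{-1})$, so $\|p\|_{L^{3/2}(B)}\le C\|f'\|_{L^1}$. The derivatives of order $j$ of the kernel of $\Psi$ are $O(|y|^{-1-j})$, uniformly in time. On $B\setminus B_{\ell-1}(0)$, the functions $p$, $\partial_t\Psi$ and $\nabla^j\Psi$, $0\le j\le2$, therefore tend to zero in $L^2_tL^\infty_y$.

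Let $\varphi\in C_c^\infty(B)$ equal $1$ on $B_{\ell-1}(0)$. Then $\tilde u-\nabla^\perp(\varphi\Psi)$ and $\Pi-\varphi p$ solve the Stokes system in the fixed disc $B$ with zero initial and boundary data. The force is $\Pi e_1/r$ plus a term that tends to zero in $L^{3/2}_tL^{6/5}_y$. By maximal regularity \cite{GS}, the pressure gradient is bounded by the force in this space. Sobolev's inequality now gives
\[
\|\Pi\|_{L^{3/2}_{t,y}}\le o(1)+CL^{-1}\|\Pi\|_{L^{3/2}_{t,y}},
\]
and the claim follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bat} G.~K. Batchelor, \emph{Slender-body theory for particles of arbitrary cross-section in Stokes flow}, J. Fluid Mech. 44 (1970).

\bibitem{BMS} A.~Bernand-Mantel, C.~B. Muratov and T.~M. Simon, \emph{A quantitative description of skyrmions in ultrathin ferromagnetic films and rigidity of degree $\pm1$ harmonic maps from $\R^2$ to $\bS^2$}, Arch. Ration. Mech. Anal. 239 (2021).

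\bibitem{CKN} L.~Caffarelli, R.~Kohn and L.~Nirenberg, \emph{Partial regularity of suitable weak solutions of the Navier--Stokes equations}, Comm. Pure Appl. Math. 35 (1982).

\bibitem{CLL} Y.~Chen, J.~Li and F.~Lin, \emph{Partial regularity for weak heat flows into spheres}, Comm. Pure Appl. Math. 48 (1995).

\bibitem{CS} Y.~Chen and M.~Struwe, \emph{Existence and partial regularity results for the heat flow for harmonic maps}, Math. Z. 201 (1989).

\bibitem{DPPW} J.~D\'avila, M.~del Pino, C.~Pesce and J.~Wei, \emph{Blow-up for the 3-dimensional axially symmetric harmonic map flow into $S^2$}, arXiv:1902.03995.

\bibitem{DHW} H.~Du, X.~Hu and C.~Wang, \emph{Suitable weak solutions for the co-rotational Beris--Edwards system in dimension three}, Arch. Ration. Mech. Anal. 238 (2020).

\bibitem{Er} J.~L. Ericksen, \emph{Hydrostatic theory of liquid crystals}, Arch. Ration. Mech. Anal. 9 (1962).

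\bibitem{Fel} M.~Feldman, \emph{Partial regularity for harmonic maps of evolution into spheres}, Comm. Partial Differential Equations 19 (1994).

\bibitem{GS} Y.~Giga and H.~Sohr, \emph{Abstract $L^p$ estimates for the Cauchy problem with applications to the Navier--Stokes equations in exterior domains}, J. Funct. Anal. 102 (1991).

\bibitem{GNT} S.~Gustafson, K.~Nakanishi and T.-P. Tsai, \emph{Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\R^2$}, Comm. Math. Phys. 300 (2010).

\bibitem{HW} J.~Hineman and C.~Wang, \emph{Well-posedness of nematic liquid crystal flow in $L^3_{\rm uloc}(\R^3)$}, Arch. Ration. Mech. Anal. 210 (2013).

\bibitem{HLLW} T.~Huang, F.~Lin, C.~Liu and C.~Wang, \emph{Finite time singularity of the nematic liquid crystal flow in dimension three}, Arch. Ration. Mech. Anal. 221 (2016).

\bibitem{JS} H.~Jia and V.~\v Sver\'ak, \emph{Local-in-space estimates near initial time for weak solutions of the Navier--Stokes equations and forward self-similar solutions}, Invent. Math. 196 (2014).

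\bibitem{LLWWZ} C.-C. Lai, F.~Lin, C.~Wang, J.~Wei and Y.~Zhou, \emph{Finite time blow-up for the nematic liquid crystal flow in dimension two}, Comm. Pure Appl. Math. 75 (2022).

\bibitem{Les} F.~M. Leslie, \emph{Some constitutive equations for liquid crystals}, Arch. Ration. Mech. Anal. 28 (1968).

\bibitem{LiW} X.~Li and D.~Wang, \emph{Global solution to the incompressible flow of liquid crystals}, J. Differential Equations 252 (2012).

\bibitem{Lin89} F.~Lin, \emph{Nonlinear theory of defects in nematic liquid crystals; phase transition and flow phenomena}, Comm. Pure Appl. Math. 42 (1989).

\bibitem{Lin98} F.~Lin, \emph{A new proof of the Caffarelli--Kohn--Nirenberg theorem}, Comm. Pure Appl. Math. 51 (1998).

\bibitem{LLW} F.~Lin, J.~Lin and C.~Wang, \emph{Liquid crystal flows in two dimensions}, Arch. Ration. Mech. Anal. 197 (2010).

\bibitem{LL96} F.~Lin and C.~Liu, \emph{Partial regularity of the dynamic system modeling the flow of liquid crystals}, Discrete Contin. Dynam. Systems 2 (1996).

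\bibitem{LW14} F.~Lin and C.~Wang, \emph{Recent developments of analysis for hydrodynamic flow of nematic liquid crystals}, Philos. Trans. R. Soc. A 372 (2014); arXiv:1408.4138.

\bibitem{LW16} F.~Lin and C.~Wang, \emph{Global existence of weak solutions of the nematic liquid crystal flow in dimension three}, Comm. Pure Appl. Math. 69 (2016).

\bibitem{RS} P.~Rapha\"el and R.~Schweyer, \emph{Stable blowup dynamics for the 1-corotational energy critical harmonic heat flow}, Comm. Pure Appl. Math. 66 (2013).

\bibitem{SW} C.~Song and A.~Waldron, \emph{Harmonic map flow for almost-holomorphic maps}, arXiv:2009.07242.

\bibitem{St85} M.~Struwe, \emph{On the evolution of harmonic mappings of Riemannian surfaces}, Comment. Math. Helv. 60 (1985).

\bibitem{St88} M.~Struwe, \emph{On the evolution of harmonic maps in higher dimensions}, J. Differential Geom. 28 (1988).

\bibitem{Top} P.~Topping, \emph{Rigidity in the harmonic map heat flow}, J. Differential Geom. 45 (1997).

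\bibitem{TDY} G.~T\'oth, C.~Denniston and J.~M. Yeomans, \emph{Hydrodynamics of topological defects in nematic liquid crystals}, Phys. Rev. Lett. 88 (2002).

\end{thebibliography}
\end{document}
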